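\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R} \def\Z{\mathbb Z} \def\cA{\mathcal A}
\def\Div{{\rm Div}} \def\Lip{{\rm Lip}} \def\supp{{\rm supp}}
\def\Homeo{{\rm Homeo}_+(\R)} \def\Aff{{\rm Aff}_+(\R)}
\def\PSL{{\rm PSL}_2(\R)} \def\tPSL{\widetilde{\rm PSL}_2(\R)}

\title[Ordering lattices in products]{Ordering lattices in products and decomposable Garside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a superrigidity theorem for the actions on the real line of a cocompact lattice in an arbitrary product of compactly generated locally compact groups: a minimal action is either an action by translations or, up to a central translation, it comes from a single factor.
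It follows that the simple groups of Burger and Mozes, and more generally the infinite simple groups that act geometrically on CAT(0) cube complexes, are not left-orderable.
Then we show that, in every minimal action of a decomposable Garside group, one of the two factors acts by translations, and we construct Garside groups having no left-orderable subgroup of finite index.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{left-order} on a group $\Gamma$ is a total order $<$ such that $\alpha<\beta$ implies $\gamma\alpha<\gamma\beta$ for all $\gamma\in\Gamma$.
A countable group carries such an order exactly when it embeds in the group $\Homeo$ of increasing homeomorphisms of the line.
So, one action on the line is enough to order a group, but to prove that a group cannot be ordered one has to control all its actions.

The braid groups were ordered by Dehornoy \cite{Deh}, and it is asked in Dehornoy--Dynnikov--Rolfsen--Wiest \cite{DDRW} whether all Garside groups can be ordered as well.
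Arcis--Paris \cite{ArcPar} showed that a chain of so-called Dehornoy structures on a Garside group produces a left-order, and they found such chains on the Artin groups of type $A$ and of dihedral type.
Their sufficient condition is rarely satisfied by other Artin groups (see Fromentin--Godelle \cite{FroGod}).
In the opposite direction, Chouraqui \cite{Cho} found Garside groups that are not left-orderable.
Her examples are virtually abelian, and therefore virtually left-orderable.

A much more rigid obstruction is hidden in the structure theory of Garside groups.
By Picantin \cite{Pic}, every Garside monoid is assembled, by means of crossed products, from Garside monoids with cyclic center.
The group of a crossed product is a cocompact lattice in a product of two locally compact groups, and this lattice may be very far from a direct product.
In particular, as we will see, the ordering problem for Garside groups contains the ordering problem for the groups that act simply transitively on a product of two trees.
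The main known result on orders on lattices is the following.

\begin{thm}[Deroin--Hurtado \cite{DerHur}]\label{thm1_1}
An irreducible lattice in a connected semisimple Lie group with finite center and real rank at least $2$ is not left-orderable.
\end{thm}

The case of $\mathbb Q$-rank at least $2$ goes back to Witte \cite{Wit}, and a $p$-adic version is proved in Morris \cite{Mor}.
These proofs rely on the structure of semisimple groups.
For lattices in products of arbitrary locally compact groups, superrigidity theorems are known for actions on Hilbert spaces (Shalom \cite{Sha}), on CAT(0) spaces (Monod \cite{Mon}), and on the circle (Bader--Furman--Shaker \cite{BFS}).
To our knowledge there was no such theorem for the line, and it was not known in general whether the simple lattices of Burger--Mozes \cite{BurMoz} can be ordered.

This paper settles the case of the line for all cocompact lattices in products.
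Let $\Gamma$ be such a lattice in $G_1\times\cdots\times G_n$, with dense projections.
We prove that a minimal non-abelian action of $\Gamma$ on $\R$ is always given, up to a central translation, by a continuous homomorphism from one factor $G_i$ to the affine group, to $\PSL$, or to a discrete group (see Theorem \ref{thm3_1}).

We use the harmonic coordinates of Deroin--Kleptsyn--Navas--Parwani \cite{DKNP}, transferred from $\Gamma$ to the ambient group as in \cite{DerHur}.
The plan of splitting a harmonic object by means of commuting averaging operators is the one followed by Shalom \cite{Sha} for Hilbert spaces.
On the line there is no invariant inner product, since each coordinate comes with its own measure.
The new point is that the error caused by this change of measure is an exact differential when it is summed over the four corners of a square (see Lemma \ref{lem5_2}).

Section \ref{Sec2} contains the background we need.
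In Section \ref{Sec3} we state the main theorem, we reduce it to the existence of a good coordinate on the line (see Theorem \ref{thm3_5}), and we deduce that several families of groups, including the Burger--Mozes groups, have no nontrivial action on the line (see Corollaries \ref{corl3_2}, \ref{corl3_3} and \ref{corl3_4}).
The coordinate is constructed in Section \ref{Sec4}, and in Section \ref{Sec5} we prove that it sees only one factor.
Section \ref{Sec6} is devoted to Garside groups (see Theorems \ref{thm6_1} and \ref{thm6_2}).
We do not treat non-cocompact lattices, and our results say nothing about indecomposable Garside groups such as the irreducible Artin groups of spherical type.

\section{Preliminaries}\label{Sec2}

An \emph{action} of a group $\Gamma$ is a homomorphism $\rho:\Gamma\to\Homeo$.
It is \emph{minimal} if all its orbits are dense.
The group $\Homeo$ is endowed with the compact-open topology.
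It contains the affine group $\Aff$ and the universal cover $\tPSL$ of $\PSL$.
For $f\in\Homeo$ we denote by $\Lip(f)$ the Lipschitz constant of $f$, and we call $\sup_x|f(x)-x|$ the \emph{displacement} of $f$.

\begin{prop}[see Ghys \cite{Ghy}, Deroin--Navas--Rivas \cite{DNR}]\label{prop2_1}
\leavevmode
\begin{itemize}
\item[(1)]
A finitely generated group that has a nontrivial action either surjects onto $\Z$ or has a minimal action.
\item[(2)]
Let $\rho$ be a minimal action of $\Gamma$.
If $\rho(\Gamma)$ is abelian, then it is conjugate to a group of translations.
Otherwise its center is trivial or infinite cyclic.
\end{itemize}
\end{prop}

The following is also classical (see Ghys \cite[Section 4.1]{Ghy}).

\begin{prop}\label{prop2_2}
Let $H$ be a non-discrete locally compact group with a continuous, faithful and minimal action on $\R$.
Then the image of $H$ is conjugate to a subgroup of $\Aff$ or of $\tPSL$.
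\end{prop}

\begin{proof}
A compact subgroup of $H$ fixes the maximum of each of its orbits, hence it is trivial.
By the Gleason--Yamabe theorem $H$ is a Lie group.
The fixed point set of its identity component $H^0$ is closed, $H$-invariant and different from $\R$, hence it is empty, and therefore $H^0$ is transitive.
By Lie's classification $H^0$ is conjugate to the group of translations, to $\Aff$, or to $\tPSL$.
The normalizer of $H^0$ in $\Homeo$ is $\Aff$ in the first two cases and is $\tPSL$ in the last one.
\end{proof}

Let $f$ be an increasing bi-Lipschitz homeomorphism of an open interval $I$.
For $t\in I$ we set
\[
\cA(f,t)=\int_{f^{-1}(t)}^{t}(f(x)-t)\,dx\,.
\]
This is the area of the region bounded by the graph of $f$ and by the horizontal and vertical lines through $(t,t)$.
Its use in this context comes from \cite{DKNP}.

\begin{lem}\label{lem2_3}
We have
\[
\frac{(f(t)-t)^2}{2\,\Lip(f)}\le\cA(f,t)\le|f(t)-t|\,|f^{-1}(t)-t|\,,\qquad
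\frac{d}{dt}\cA(f,t)=f(t)+f^{-1}(t)-2t\,.
\]
\end{lem}

\begin{proof}
The region contains a right triangle with legs $|f(t)-t|$ and $|f(t)-t|/\Lip(f)$, and it lies in a rectangle with sides $|f(t)-t|$ and $|f^{-1}(t)-t|$.
The derivative is given by the Leibniz rule, where the lower limit does not contribute because the integrand vanishes there.
\end{proof}

Finally, we recall the terminology of \cite{ArcPar}.
Let $M$ be a submonoid of a group $G$ with $M\cap M^{-1}=\{1\}$.
We write $\alpha\le_L\beta$ if $\alpha^{-1}\beta\in M$ and $\alpha\le_R\beta$ if $\beta\alpha^{-1}\in M$.
An element $\Delta\in M$ is \emph{balanced} if it has the same divisors in $M$ for both orders.
The set of these divisors is then denoted by $\Div(\Delta)$.
The triple $(G,M,\Delta)$ is a \emph{Garside structure} if $\Delta$ is balanced, the factorizations of any given element of $M$ into nontrivial elements have bounded length, $\Div(\Delta)$ is a finite generating set of $M$ and of $G$, and $(G,\le_R)$ is a lattice.
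Since inversion is an anti-isomorphism from $(G,\le_L)$ to $(G,\le_R)$, the last condition can be checked on $\le_L$.
A \emph{parabolic substructure} is a triple $(G_\delta,M_\delta,\delta)$, where $\delta$ is balanced, $G_\delta$ and $M_\delta$ are the subgroup and the submonoid generated by $\Div(\delta)$, and $\Div(\delta)=\Div(\Delta)\cap M_\delta$.

\section{Actions of lattices in products}\label{Sec3}

In Sections \ref{Sec3} to \ref{Sec5} the groups $G_1,\dots,G_n$ are locally compact, second countable and compactly generated, $G=G_1\times\cdots\times G_n$, and $\Gamma$ is a cocompact lattice in $G$.
Then $\Gamma$ is finitely generated and $G$ is unimodular.
We denote by $g_i$ the $i$-th coordinate of $g\in G$.
We say that $\Gamma$ is \emph{irreducible} if its projection to each $G_i$ is dense.
This can always be achieved by replacing each $G_i$ with the closure of the projection of $\Gamma$, which is cocompact in $G_i$ and therefore compactly generated.
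Our main result is the following.

\begin{thm}\label{thm3_1}
Assume that $\Gamma$ is irreducible.
Let $\rho$ be a minimal action of $\Gamma$ that is not conjugate to an action by translations.
Then there exists $i\in\{1,\dots,n\}$ such that, up to conjugation, one of the following holds.
\begin{itemize}
\item[(1)]
We have $\rho(\Gamma)\subset\Aff$, and $\rho$ is the restriction of a continuous homomorphism $G\to G_i\to\Aff$.
\item[(2)]
We have $\rho(\Gamma)\subset\tPSL$, and the induced homomorphism $\Gamma\to\PSL$ is the restriction of a continuous homomorphism $G\to G_i\to\PSL$.
\item[(3)]
The center $C$ of $\rho(\Gamma)$ is trivial or infinite cyclic, and $\Gamma\to\rho(\Gamma)/C$ is the restriction of a continuous homomorphism $G\to G_i\to\rho(\Gamma)/C$, where $\rho(\Gamma)/C$ is discrete.
\end{itemize}
\end{thm}

We give three consequences before turning to the proof.

\begin{corl}\label{corl3_2}
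Assume that $n=2$, that $G_1$ and $G_2$ are not compact, and that $\Gamma$ is simple.
Then every action of $\Gamma$ is trivial.
In particular, the finitely presented torsion-free simple groups of Burger--Mozes \cite{BurMoz} and Rattaggi \cite{Rat} are not left-orderable.
\end{corl}

\begin{proof}
We can assume that $\Gamma$ is irreducible.
Suppose that $\Gamma$ has a nontrivial action.
By Proposition \ref{prop2_1} it has a minimal action, which is faithful because $\Gamma$ is simple.
In cases (1) and (2) of Theorem \ref{thm3_1} the group $\Gamma$ is linear, hence residually finite, which is impossible.
In case (3), say with $i=1$, we have $C=\{1\}$, hence the kernel $U$ of $G_1\to\rho(\Gamma)$ is an open subgroup such that $\Gamma\cap(U\times G_2)=\{1\}$.
But this intersection is cocompact in the non-compact group $U\times G_2$: contradiction.
\end{proof}

\begin{corl}\label{corl3_3}
Assume that $n\ge2$, that $\Gamma$ is irreducible, and that each $G_i$ is non-discrete, topologically simple, and not isomorphic to $\PSL$.
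Then every action of $\Gamma$ is trivial.
\end{corl}

\begin{proof}
Every continuous homomorphism from $G_i$ to $\R$, to $\Aff$, or to a discrete group is trivial.
A nontrivial one to $\PSL$ would be injective, hence $G_i$ would be a connected non-solvable Lie group, and therefore it would be isomorphic to $\PSL$.
So, by Theorem \ref{thm3_1} and Proposition \ref{prop2_1}, a nontrivial action of $\Gamma$ would give a nontrivial homomorphism $\Gamma\to\R$.
This is impossible because, by Shalom \cite{Sha}, every homomorphism $\Gamma\to\R$ extends continuously to $G$.
\end{proof}

\begin{corl}\label{corl3_4}
An infinite simple group that acts properly and cocompactly on a CAT(0) cube complex is not left-orderable.
\end{corl}

\begin{proof}
Let $\Lambda$ be such a group.
By Caprace--Sageev \cite[Theorem A]{CapSag} there is an invariant convex subcomplex $X$ such that either $X$ is a product of two unbounded complexes or some element of $\Lambda$ acts on $X$ as a contracting isometry.
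In the second case $\Lambda$ is virtually cyclic or SQ-universal (see Sisto \cite{Sis}, Dahmani--Guirardel--Osin \cite{DGO}), hence it is not simple.
In the first case $\Lambda$ permutes the finitely many irreducible factors of $X$ (see \cite{CapSag}), hence it preserves each of them.
So, $\Lambda$ is a cocompact lattice in ${\rm Aut}(X_1)\times{\rm Aut}(X_2)$ for some decomposition $X=X_1\times X_2$ with $X_1,X_2$ unbounded, and Corollary \ref{corl3_2} applies.
\end{proof}

Theorem \ref{thm3_1} rests on the following statement, whose proof occupies Sections \ref{Sec4} and \ref{Sec5}.

\begin{thm}\label{thm3_5}
Let $\rho$ be a minimal action of $\Gamma$.
Then there exists $i\in\{1,\dots,n\}$ such that, after conjugating $\rho$:
\begin{itemize}
\item[(a)]
each $\rho(\gamma)$ has finite displacement;
\item[(b)]
$\Lip(\rho(\gamma))$ is bounded when $\gamma_i$ stays in a compact subset of $G_i$, and it tends to $1$ when $\gamma_i$ tends to $1$.
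\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm3_1}]
We take $i$ and $\rho$ as in Theorem \ref{thm3_5}.
By Proposition \ref{prop2_1} the group $\rho(\Gamma)$ is not abelian.
Let $L$ be the closure of $\{(\gamma_i,\rho(\gamma))\mid\gamma\in\Gamma\}$ in $G_i\times\Homeo$.
By (b), applied to $\gamma$ and to $\gamma^{-1}$, and by the Arzel\`a--Ascoli theorem, the map $L\to G_i\times\R$, $(g,f)\mapsto(g,f(0))$, is proper.
So, $L$ is a locally compact group.

Set $Z=\{f\mid(1,f)\in L\}$.
By (b) this is a closed group of translations, and it is normalized by $\rho(\Gamma)$.
If $Z$ contained all the translations, then $\rho(\Gamma)$ would consist of affine maps of finite displacement, that is, of translations.
Hence $Z$ is trivial or infinite cyclic.
Since $\rho(\Gamma)$ preserves the orientation, it centralizes $Z$.

Let $(\alpha_j)$ be a sequence in $\Gamma$ whose $i$-th coordinates tend to $1$, and let $\beta\in\Gamma$.
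We claim that
\begin{equation}\label{eq3_1}
c_j=\alpha_j\beta\alpha_j^{-1}\beta^{-1}\ \text{ tends to the identity in }L\,.
\end{equation}
The $i$-th coordinate of $c_j$ tends to $1$.
The displacement of $\rho(\alpha_j\beta\alpha_j^{-1})$ is at most $\Lip(\rho(\alpha_j))$ times that of $\rho(\beta)$, hence $\rho(c_j)(0)$ is bounded.
So, $(c_j)$ stays in a compact subset of $L$, and its limit points are of the form $(1,z)$ with $z\in Z$.
If $Z\neq\{1\}$, then the translation number is a continuous class function on the centralizer of $Z$.
The element $z\rho(\beta)$ is a limit of conjugates of $\rho(\beta)$, hence it has the same translation number as $\rho(\beta)$, and therefore $z=1$.
This proves \eqref{eq3_1}.

Let $H$ be the quotient of $L$ by the kernel of its action on $\R$.

{\it Case 1: $H$ is discrete.}
By \eqref{eq3_1}, $\rho(\alpha_j)$ commutes with $\rho(\beta)$ for $j$ large enough.
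Since $\Gamma$ is finitely generated, there is a neighborhood $U$ of $1$ in $G_i$ such that $\rho(\gamma)$ lies in the center $C$ of $\rho(\Gamma)$ whenever $\gamma_i\in U$.
So, $\Gamma\to\rho(\Gamma)/C$ factors through the projection of $\Gamma$ to $G_i$ and is continuous on this dense subgroup, hence it extends to $G_i$.
Together with Proposition \ref{prop2_1}\,(2) this gives (3).

{\it Case 2: $H$ is not discrete.}
By Proposition \ref{prop2_2} we can conjugate $\rho(\Gamma)$ into $\Aff$ or into $\tPSL$.
Let $\pi$ be the resulting homomorphism from $\Gamma$ to $\Aff$ or to $\PSL$.
By \eqref{eq3_1} we have $\pi(\alpha_j\beta\alpha_j^{-1})\to\pi(\beta)$.
Hence $\pi(\alpha_j)x\to x$ whenever $x$ is the attracting fixed point of a contracting affine map, or of a hyperbolic element, of the form $\pi(\beta)$.
Since $\rho$ is minimal and $\rho(\Gamma)$ is not abelian, there are infinitely many such points $x$, and therefore $\pi(\alpha_j)\to1$.
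As in Case 1 it follows that $\pi$ extends continuously to $G_i$.
This gives (1) or (2).
\end{proof}

\section{Harmonic coordinates}\label{Sec4}

We now fix a nontrivial action of $\Gamma$, that we write $x\mapsto\gamma x$.
We normalize the Haar measure so that $\Gamma\backslash G$ has mass $1$.
For each $i$ we choose a continuous, symmetric, compactly supported probability density $k_i$ on $G_i$ such that $S_i=\{k_i>0\}$ contains $1$ and generates $G_i$.
We set $k(s)=k_1(s_1)\cdots k_n(s_n)$ and $S=S_1\times\cdots\times S_n$.
Every compact subset of $G$ lies in some $S^r$, hence the convolution power $k^{*r}$ is bounded below on it by a positive constant.
For any object $b$ depending on $g\in G$ we set
\[
(P_ib)_g=\int_{G_i}b_{gs}\,k_i(s)\,ds\,,\qquad (Pb)_g=\int_Gb_{gs}\,k(s)\,ds\,.
\]
The operators $P_i$ commute and $P=P_1\cdots P_n$.
By the maximum principle, a continuous function on $\Gamma\backslash G$ fixed by $P$ is constant.

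\begin{defin}
A \emph{family} is a collection $\nu=(\nu_g)_{g\in G}$ of Radon measures on $\R$ that depends continuously on $g$ for the vague topology and satisfies $\gamma_*\nu_g=\nu_{\gamma g}$ for all $\gamma\in\Gamma$.
It is \emph{harmonic} if $\nu\neq0$ and $P\nu=\nu$.
A \emph{harmonic coordinate} for $\nu$ is a continuous function $F:G\times\R\to\R$, $(g,x)\mapsto F_g(x)$, such that:
\begin{itemize}
\item[(a)]
each $F_g$ lies in $\Homeo$, and $dF_g=\nu_g$;
\item[(b)]
$F_{\gamma g}(\gamma x)=F_g(x)$ for all $\gamma\in\Gamma$;
\item[(c)]
$PF=F$;
\item[(d)]
for each compact set $K\subset G$, $|F_{gs}(x)-F_g(x)|$ is bounded for $g\in G$, $s\in K$ and $x\in\R$.
\end{itemize}
\end{defin}

This section establishes the following.
It is an analogue for $G$ of the results proved in \cite{DKNP} for random walks on $\Gamma$.

\begin{prop}\label{prop4_1}
Assume that the action is minimal.
Then there exists a harmonic family $\nu$ that has a harmonic coordinate and is such that every family $\nu'$ with $\nu'\le\nu$ and $P\nu'\le\nu'$ is a scalar multiple of $\nu$.
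\end{prop}

\begin{lem}\label{lem4_2}
Let $\nu$ be a harmonic family.
There is a function $\eta:G\to[0,\infty)$, bounded on compact sets and tending to $0$ at the identity, such that $|\nu_{gs}-\nu_g|\le\eta(s)\,\nu_g$ for all $g,s\in G$.
\end{lem}

\begin{proof}
We have $\nu_{gs}-\nu_g=\int\nu_{gh}\,(k(s^{-1}h)-k(h))\,dh$ and $\nu_g=\int\nu_{gh}\,k^{*r}(h)\,dh$ for all $r\ge1$.
When $s$ stays in a compact set, the functions $h\mapsto k(s^{-1}h)-k(h)$ are uniformly bounded and supported in a fixed compact set, on which some $k^{*r}$ is bounded below.
They tend uniformly to $0$ when $s$ tends to $1$.
\end{proof}

Let $Y$ be the quotient of $G\times\R$ by the diagonal action of $\Gamma$.
The group $G$ acts on the right on $Y$, hence $P$ acts on $C_c(Y)$ and, by duality, on the Radon measures on $Y$.
A family $\nu$ defines the $\Gamma$-invariant measure $\int\delta_g\otimes\nu_g\,dg$ on $G\times\R$, hence a Radon measure $\mu_\nu$ on $Y$, and $\mu_\nu$ determines $\nu$.
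Since $k$ is symmetric and $G$ is unimodular, $\mu_{P\nu}=P\mu_\nu$.

\begin{lem}\label{lem4_3}
Assume that the action is minimal.
Then there is a harmonic family $\nu$ such that every harmonic family $\nu'\le\nu$ is a scalar multiple of $\nu$.
\end{lem}

\begin{proof}
Let $\mu$ be a nonzero $P$-invariant Radon measure on $Y$ and let $\tilde\mu$ be its lift to $G\times\R$.
The formula $\nu_g(f)=\int k(h^{-1}g)f(x)\,d\tilde\mu(h,x)$ defines a family such that $\mu_\nu=P\mu=\mu$.
So, harmonic families correspond bijectively to nonzero $P$-invariant Radon measures on $Y$.

Take a nonzero $f_0\ge0$ in $C_c(Y)$.
By minimality every $G$-orbit is dense in $Y$, hence the open sets $\{P^rf_0>0\}$ cover $Y$.
So, for each $f\in C_c(Y)$ there are $C$ and $r_0$ such that
\begin{equation}\label{eq4_1}
|f|\le C\sum_{r=0}^{r_0}P^rf_0\,.
\end{equation}
Choose a sequence $(y_j)$ that leaves every compact subset of $Y$, and numbers $q_j\in[1/2,1)$ tending to $1$.
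Set $\mu_j(f)=c_j\sum_{r\ge0}q_j^rP^rf(y_j)$, where $c_j$ is chosen so that $\mu_j(f_0)=1$.
We have $\mu_j(P^rf_0)\le2^r$, hence, by \eqref{eq4_1}, a subsequence of $(\mu_j)$ converges vaguely to a measure $\mu$ with $\mu(f_0)=1$.
For $f\in C_c(Y)$ and $j$ large enough we have $\mu_j(f)-q_j\mu_j(Pf)=c_jf(y_j)=0$, hence $P\mu=\mu$.

Again by \eqref{eq4_1}, the $P$-invariant measures $\mu$ with $\mu(f_0)=1$ form a compact convex set, and every nonzero $P$-invariant measure is proportional to one of them.
An extreme point of this set gives the required family.
\end{proof}

Let $\nu$ be a harmonic family and let $F$ be a continuous function satisfying (b) such that each $F_g$ is a primitive of $\nu_g$ and a homeomorphism from $\R$ onto a fixed open interval $I$.
We set $f_{g,h}=F_h\circ F_g^{-1}$.
Then $f_{\gamma g,\gamma h}=f_{g,h}$, $f_{h,g}=f_{g,h}^{-1}$, and $\Lip(f_{g,gs})\le1+\eta(s)$.
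For a symmetric compactly supported probability measure $\kappa$ on $G$ and for $t\in I$ we set
\[
A_\kappa(t)=\int_{\Gamma\backslash G}\int_G\cA(f_{g,gs},t)\,d\kappa(s)\,dg\ \ge0\,.
\]
The measure $d\kappa(s)\,dg$ is invariant under $(g,s)\mapsto(gs,s^{-1})$, hence, by Lemma \ref{lem2_3},
\begin{equation}\label{eq4_2}
A_\kappa'(t)=2\int_{\Gamma\backslash G}\int_G(f_{g,gs}(t)-t)\,d\kappa(s)\,dg\,.
\end{equation}

\begin{lem}\label{lem4_4}
Let $\nu$ be a harmonic family whose measures have full support and no atom.
Then $\nu$ has a harmonic coordinate.
\end{lem}

\begin{proof}
{\it Part (1): half-lines have infinite mass.}
Suppose that $\nu_g((-\infty,0])$ is finite for some $g$, hence for all $g$ by Lemma \ref{lem4_2}.
Set $F_g(x)=\nu_g((-\infty,x])$.
Then $F$ is continuous and satisfies (b) and (c).
The total mass of $\nu_g$ is either always infinite or a continuous function on $\Gamma\backslash G$ fixed by $P$, hence all the $F_g$ have the same image $I=(0,T)$.
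By \eqref{eq4_2} the function $A_k$ is constant.
For $s\in\supp(k)$ the maps $f_{g,gs}^{\pm1}$ are uniformly Lipschitz and tend to $0$ at $0$, hence $A_k(t)=O(t^2)$ by Lemma \ref{lem2_3}, and therefore $A_k=0$.
So, $f_{g,gs}$ is the identity for all $g\in G$ and $s\in S$, hence $F_g$ does not depend on $g$.
By (b) the action is then trivial: contradiction.
The other half-line is treated in the same way.

{\it Part (2): construction of $F$.}
Take $\chi\ge0$ in $C_c(G)$ such that $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}g)=1$ for all $g$, and set
\[
F_g(x)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}g)\int_{\gamma\cdot0}^xd\nu_g\,.
\]
This function is continuous and satisfies (a) and (b).
Since $P\nu=\nu$, the difference $c=PF-F$ does not depend on $x$, hence it is a continuous function on $\Gamma\backslash G$.
By \eqref{eq4_2} we have $A_k'=2\int c$.
Since $A_k\ge0$ on the whole line, it follows that $\int c=0$.
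The operator $P$ is compact on $C(\Gamma\backslash G)$ and fixes only the constants, hence the image of $1-P$ is the space of functions with zero mean.
We choose $b$ such that $(1-P)b=c$ and we replace $F$ with $F+b$.
Now (c) holds.

{\it Part (3): proof of (d).}
Let $\Omega$ be a compact set such that $\Gamma\Omega=G$, and let $K$ be a compact set containing $1$.
Choose $r$ such that $\kappa=k^{*r}$ is bounded below on $\Omega^{-1}\Omega K\,\supp(k)$.
By (c) and \eqref{eq4_2} the function $A_\kappa$ is constant.
So, by Lemma \ref{lem2_3}, there is a constant $B$ such that, for each $t\in\R$, we can find $z\in\Omega$ with
\[
\int_G(f_{z,zs}(t)-t)^2\,\kappa(s)\,ds\le B\,.
\]
Let $h\in\Omega K$.
By (c) we have $f_{z,h}(t)-t=\int(f_{z,hs}(t)-t)\,k(s)\,ds$.
By the choice of $\kappa$ and the Cauchy--Schwarz inequality it follows that $|f_{z,h}(t)-t|\le B'$, where $B'$ depends neither on $t$ nor on $h$.
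For $g,h\in\Omega K$ we have $f_{g,h}=f_{z,h}\circ f_{z,g}^{-1}$, and the maps $f_{z,h}$ and $f_{z,g}^{-1}$ have Lipschitz constants at most some fixed $C$.
Hence $|f_{g,h}(t)-t|\le C^2B'+B'$.
Together with (b) this gives (d).
\end{proof}

From now on we fix a smooth function $\psi:\R\to[0,1]$ which is equal to $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.
For $R\ge1$ we set $\varphi_R(t)=\psi(t/R)^2$.

\begin{lem}\label{lem4_5}
Let $\nu$ be a harmonic family that has a harmonic coordinate $F$.
Let $\nu'$ be a family such that $\nu'\le\nu$ and $P\nu'\le\nu'$.
Then $P\nu'=\nu'$.
\end{lem}

\begin{proof}
The map $(g,x)\mapsto(\Gamma g,F_g(x))$ identifies $Y$ with $(\Gamma\backslash G)\times\R$ and $\mu_\nu$ with $dg\,dt$.
Set $\Phi_R=\varphi_R\circ F\in C_c(Y)$.
By (c), (d) and Taylor's formula there is a constant $C$ such that $|\Phi_R-P\Phi_R|\le CR^{-2}$, and this difference vanishes outside $\{|F|\le2R+C\}$.
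Hence
\[
(\mu_{\nu'}-P\mu_{\nu'})(\Phi_R)=\mu_{\nu'}(\Phi_R-P\Phi_R)\le\mu_\nu(|\Phi_R-P\Phi_R|)=O(1/R)\,.
\]
The measure $\mu_{\nu'}-P\mu_{\nu'}$ is non-negative and $\Phi_R=1$ on $\{|F|\le R\}$, so this measure is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4_1}]
Let $\nu$ be the family of Lemma \ref{lem4_3}.
By Lemma \ref{lem4_2} the support of $\nu_g$ and its set $D$ of atoms do not depend on $g$, hence they are $\Gamma$-invariant.
By minimality the support is $\R$.
In view of Lemmas \ref{lem4_4} and \ref{lem4_5} it remains to show that $D=\emptyset$.

Suppose that $D\neq\emptyset$.
For $x\in D$ set $a_x(g)=\nu_g(\{x\})$.
This function is positive, continuous and fixed by $P$.
We replace each $x\in D$ with the interval $\{x\}\times[0,1]$, and we denote by $\ell_x$ the uniform probability measure on this interval.
We obtain a new line on which $\Gamma$ acts, with $\gamma(x,\theta)=(\gamma x,\theta)$.
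Replacing each atom $a_x(g)\delta_x$ with $a_x(g)\ell_x$ gives a harmonic family $\hat\nu$ on this line, with full support and no atom.
By Lemma \ref{lem4_4} it has a harmonic coordinate.

Let $\omega(a)=a/(1+a)$ and $\nu'_g=\sum_{x\in D}\omega(a_x(g))\,\ell_x$.
Then $\nu'$ is a family, $\nu'\le\hat\nu$, and $P\nu'\le\nu'$ because $\omega$ is concave.
By Lemma \ref{lem4_5} we have $P(\omega\circ a_x)=\omega\circ a_x=\omega\circ Pa_x$.
Since $\omega$ is strictly concave, $a_x$ is constant on each set $gS$, hence on $G$.
So, $\nu_1(\{\gamma x\})=a_x(\gamma^{-1})$ does not depend on $\gamma$.
This is impossible because $\Gamma x$ is dense and $\nu_1$ is locally finite.
\end{proof}

\section{Splitting the coordinate}\label{Sec5}

In this section the action is minimal, $\nu$ is the family of Proposition \ref{prop4_1}, and $F$ is a harmonic coordinate for $\nu$.
We show that $\nu_g$ depends on only one coordinate of $g$, and we deduce Theorem \ref{thm3_5}.

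\begin{lem}\label{lem5_1}
We have $P_iF=F$ for all $i\in\{1,\dots,n\}$.
\end{lem}

\begin{proof}
The family $P_i\nu$ is harmonic, and it is bounded by a multiple of $\nu$ by Lemma \ref{lem4_2}.
Hence $P_i\nu=\lambda\nu$ for some $\lambda$, that is, $P_iF-\lambda F$ does not depend on $x$.
Since $P_iF-F$ is bounded and $F$ is not, we have $\lambda=1$.
So, $c=P_iF-F$ is a continuous function on $\Gamma\backslash G$.
It is fixed by $P$, hence it is constant.
Let $\kappa$ be the measure $k_i(s)\,ds$ on the subgroup $G_i$.
By \eqref{eq4_2} we have $A_\kappa'=2c$, and $A_\kappa\ge0$ on $\R$, therefore $c=0$.
\end{proof}

The next lemma is the heart of the proof.
It concerns four coordinates placed at the corners of a square.

\begin{lem}\label{lem5_2}
For each $B>0$ there is a constant $C$ with the following property.
Let $F_{\varepsilon,\delta}$, for $\varepsilon,\delta\in\{\pm1\}$, be four elements of $\Homeo$ whose differences are bounded by $B$.
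Set $z=\frac14\sum F_{\varepsilon,\delta}$ and $w=\frac14\sum\varepsilon\delta F_{\varepsilon,\delta}$.
For $R\ge1$ set
\[
J=\sum_{\varepsilon,\delta}\int_\R(F_{-\varepsilon,\delta}-F_{\varepsilon,\delta})(F_{\varepsilon,-\delta}-F_{\varepsilon,\delta})\,\varphi_R(F_{\varepsilon,\delta})\,dF_{\varepsilon,\delta}\,.
\]
Then $J\ge8\int\varphi_R(z)\,w^2\,dz-C/R$.
\end{lem}

\begin{proof}
Set $u=\frac14\sum\varepsilon F_{\varepsilon,\delta}$ and $v=\frac14\sum\delta F_{\varepsilon,\delta}$.
We take $z$ as the variable on the line.
Since the four functions are increasing, $u$, $v$ and $w$ are $1$-Lipschitz functions of $z$.
They are bounded by $B$.
We have
\begin{gather*}
F_{\varepsilon,\delta}=z+y\,,\quad\text{where }y=\varepsilon u+\delta v+\varepsilon\delta w\,,\\
(F_{-\varepsilon,\delta}-F_{\varepsilon,\delta})(F_{\varepsilon,-\delta}-F_{\varepsilon,\delta})=4\,(w^2+\varepsilon\delta\,uv+\delta\,uw+\varepsilon\,vw)\,.
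\end{gather*}
Write $\varphi=\varphi_R$.
The constants in the $O$-terms below depend only on $B$ and $\psi$.
We have $\varphi(z+y)=\varphi(z)+\varphi'(z)y+O(R^{-2})$, and the error vanishes for $|z|>2R+B$.
So, if $\langle\cdot\rangle$ denotes the average over the four values of $(\varepsilon,\delta)$, then
\[
\frac J{16}=\int\big\langle(w^2+\varepsilon\delta\,uv+\delta\,uw+\varepsilon\,vw)(\varphi+\varphi'y)(1+y')\big\rangle\,dz+O(1/R)\,.
\]
The coefficient of $\varphi$ in the integrand is
\[
w^2+uvw'+uwv'+vwu'=w^2+(uvw)'\,.
\]
The coefficient of $\varphi'$ is
\[
\big\langle\varepsilon\delta\,uv\,(\varepsilon u+\delta v)(1+y')\big\rangle+O(|w|)=uv\,(uv'+vu')+O(|w|)=\tfrac12(u^2v^2)'+O(|w|)\,.
\]
Integration by parts gives $\int\varphi\,(uvw)'\,dz=-\int\varphi'uvw\,dz$ and $\int\varphi'\,(u^2v^2)'\,dz=-\int\varphi''u^2v^2\,dz=O(1/R)$.
Hence there is a constant $C_1$ such that
\[
\frac J{16}\ge\int\varphi\,w^2\,dz-C_1\int|\varphi'|\,|w|\,dz-\frac{C_1}R\,.
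\]
Finally, $|\varphi'|=O(R^{-1})\sqrt\varphi$ and $\varphi'$ vanishes outside $[-2R,2R]$, therefore $C_1\int|\varphi'|\,|w|\,dz\le\frac12\int\varphi\,w^2\,dz+O(1/R)$.
\end{proof}

\begin{lem}\label{lem5_3}
Let $i\in\{1,\dots,n\}$ and $s\in G_i$.
Then the function $F_{gs}-F_g$ depends only on the $i$-th coordinate of $g$.
\end{lem}

\begin{proof}
Let $j\neq i$.
We consider $\Sigma=(\Gamma\backslash G)\times S_i\times S_j$ with the probability measure $dg\,k_i(s)\,ds\,k_j(s')\,ds'$.
For $R\ge1$ we set
\[
J_0(g,s,s')=\int_\R(F_{gs}-F_g)(F_{gs'}-F_g)\,\varphi_R(F_g)\,dF_g\,.
\]
By (b) and (d) this is a well-defined bounded function on $\Sigma$.
Its integral with respect to $s$ is zero by Lemma \ref{lem5_1}, hence $\int_\Sigma J_0=0$.

Since $s$ and $s'$ commute, the two involutions
\[
(g,s,s')\mapsto(gs,s^{-1},s')\,,\qquad(g,s,s')\mapsto(gs',s,s'^{-1})
\]
generate a group of order $4$, and this group preserves the measure on $\Sigma$.
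The sum of the four translates of $J_0$ under this group is the quantity $J$ of Lemma \ref{lem5_2} for
\[
F_{1,1}=F_g\,,\quad F_{-1,1}=F_{gs}\,,\quad F_{1,-1}=F_{gs'}\,,\quad F_{-1,-1}=F_{gss'}\,.
\]
By (d) the same constant $B$ can be used at all the points of $\Sigma$.
So,
\[
0=\int_\Sigma J\ge8\int_\Sigma\int_\R\varphi_R(z)\,w^2\,dz-\frac CR\,.
\]
Letting $R$ tend to infinity we see that $w$ vanishes almost everywhere, hence everywhere by continuity.
In other words, $F_{gs's}-F_{gs'}=F_{gs}-F_g$ for all $g\in G$, $s\in S_i$ and $s'\in S_j$.
Since $S_j$ generates $G_j$ for each $j\neq i$, this proves the lemma when $s\in S_i$.
The general case follows by writing $s$ as a product of elements of $S_i$.
\end{proof}

\begin{lem}\label{lem5_4}
There exists $i\in\{1,\dots,n\}$ such that $\nu_g$ depends only on $g_i$.
\end{lem}

\begin{proof}
Fix $i$ and let $\nu'_g=\inf_{s\in G_i}\nu_{gs}$, where the infimum is taken in the lattice of Radon measures.
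We have $\gamma_*\nu'_g=\nu'_{\gamma g}$, and $\nu'_g$ does not depend on $g_i$.
If $h\in G$ satisfies $h_i=1$, then $\nu'_{gh}=\inf_s\nu_{gsh}$ lies between $(1-\eta(h))\nu'_g$ and $(1+\eta(h))\nu'_g$.
So, $\nu'$ is a family.
For $s\in G_i$ and $h\in G$ we have $gsh\in ghG_i$, hence $\nu'_{gh}\le\nu_{gsh}$.
Integrating in $h$ we get $(P\nu')_g\le\nu_{gs}$, and therefore $P\nu'\le\nu'$.
Since $\nu'\le\nu$, Proposition \ref{prop4_1} gives $\lambda_i\ge0$ such that $\nu'=\lambda_i\nu$.

{\it Case 1: $\lambda_i=0$ for some $i$.}
Then $\nu_g=\nu_g-\nu'_g=\sup_{s\in G_i}(\nu_g-\nu_{gs})$, and this depends only on $g_i$ by Lemma \ref{lem5_3}.

{\it Case 2: $\lambda_i>0$ for all $i$.}
Then $\nu_g$ depends on none of the coordinates of $g$, and any $i$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3_5}]
We conjugate the action by $F_1$, the coordinate at the identity of $G$.
Since $F_1(\gamma x)=F_{\gamma^{-1}}(x)$, the element $\gamma$ now acts by $F_{\gamma^{-1}}\circ F_1^{-1}$.
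This map has finite displacement by (d).
Let $i$ be given by Lemma \ref{lem5_4}.
Then $\nu_{\gamma^{-1}}=\nu_{\gamma_i^{-1}}$, hence, by Lemma \ref{lem4_2}, the derivative of this map lies almost everywhere between $1-\eta(\gamma_i^{-1})$ and $1+\eta(\gamma_i^{-1})$.
\end{proof}

\section{Decomposable Garside groups}\label{Sec6}

In this section the letter $G$ denotes a Garside group.

\begin{defin}
A Garside structure $(G,M,\Delta)$ is \emph{decomposable}, with \emph{factors} $G_1$ and $G_2$, if it has two nontrivial parabolic substructures $(G_1,M_1,\Delta_1)$ and $(G_2,M_2,\Delta_2)$ such that $G_1\cap G_2=\{1\}$ and
\[
\Div(\Delta)=\Div(\Delta_1)\,\Div(\Delta_2)=\Div(\Delta_2)\,\Div(\Delta_1)\,.
\]
\end{defin}

This is the situation of the crossed products of Picantin \cite{Pic}, also called Zappa--Sz\'ep products (see Gebhardt--Tawn \cite{GebTaw}).
The factors need not commute, even virtually.
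We prove the following two results.

\begin{thm}\label{thm6_1}
Let $(G,M,\Delta)$ be a decomposable Garside structure with factors $G_1$ and $G_2$, and let $\rho$ be a minimal action of $G$.
Then $\rho(G_1)$ or $\rho(G_2)$ is conjugate to a group of translations.
In particular, the kernel of $\rho$ contains the commutator subgroup of one of the factors.
\end{thm}

\begin{thm}\label{thm6_2}
There is a Garside group $G$ with an infinite simple normal subgroup $\Lambda_0$ such that $G/\Lambda_0$ is virtually $\Z^2$, and such that $\Lambda_0$ lies in the kernel of every action of every finite index subgroup of $G$.
In particular, no finite index subgroup of $G$ is left-orderable.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm6_1}]
Set $D_j=\Div(\Delta_j)$.
For $b\in D_2$ we have $bD_1\subset D_1D_2$, hence $b$ maps the finite subset $D_1G_2/G_2$ of $G/G_2$ into itself, and therefore permutes it.
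So, $G_2D_1\subset D_1G_2$.
Starting from $D_2^{-1}D_1^{-1}=D_1^{-1}D_2^{-1}$ we get $G_2D_1^{-1}\subset D_1^{-1}G_2$ in the same way.
It follows that $G_2$ preserves each of the finite sets $(D_1\cup D_1^{-1})^rG_2/G_2$, and that these sets cover $G/G_2$.
Hence $G=G_1G_2$ and the orbits of $G_2$ in $G/G_2$ are finite.
The same holds with the indices exchanged.

Let $K_1$ (resp. $K_2$) be the closure of the image of $G$ in the permutation group of $G/G_2$ (resp. $G/G_1$), for the topology of pointwise convergence.
Let $V_j\subset K_j$ be the stabilizer of the trivial coset.
It is open, and it is compact because its orbits are finite.
So, $K_j$ is locally compact, second countable and compactly generated.
The group $G$ acts simply transitively on $(G/G_2)\times(G/G_1)$, hence it is a cocompact lattice in $K_1\times K_2$.

We apply Theorem \ref{thm3_5}, and we can assume that it gives $i=1$.
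The subgroup $G_2$ projects into the compact group $V_1$, hence the elements of $\rho(G_2)$ are uniformly bi-Lipschitz.
The supremum of the images of the Lebesgue measure under $\rho(G_2)$ is then an invariant measure with density bounded above and below.
A primitive of this measure conjugates $\rho(G_2)$ to a group of translations.
\end{proof}

Let $T_1$ and $T_2$ be two regular locally finite trees of degree at least $3$, with base vertices $o_1$ and $o_2$.
Let $\Lambda$ be a subgroup of ${\rm Aut}(T_1)\times{\rm Aut}(T_2)$ that acts simply transitively on the vertices of $T_1\times T_2$.
For $\lambda\in\Lambda$ we set $|\lambda|_j=d(o_j,\lambda o_j)$.
The parity of $|\lambda|_j$ defines a homomorphism $\Lambda\to\Z/2\Z$.
We set
\begin{gather*}
G=\{(\lambda,p_1,p_2)\in\Lambda\times\Z^2\mid p_j\equiv|\lambda|_j\pmod2\text{ for }j=1,2\}\,,\\
M=\{(\lambda,p_1,p_2)\in G\mid p_j\ge|\lambda|_j\text{ for }j=1,2\}\,,\qquad\Delta=(1,2,2)\,.
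\end{gather*}
The idea of making a group Garside by adding central coordinates is taken from Haettel--Huang \cite{HaeHua}.

\begin{lem}\label{lem6_3}
The triple $(G,M,\Delta)$ is a Garside structure.
\end{lem}

\begin{proof}
By the triangle inequality $M$ is a submonoid.
The homomorphism $p_1+p_2$ is positive on $M\setminus\{1\}$, hence $M\cap M^{-1}=\{1\}$ and the factorizations of an element have bounded length.
The element $\Delta$ is central, hence balanced.
The set $\Div(\Delta)$ is defined by $|\lambda|_j\le p_j\le2-|\lambda|_j$, so it is finite.

Let $\alpha=(\lambda,p_1,p_2)\in M$ with $p_1\ge1$.
There is a neighbor $x$ of $o_1$ such that $d(x,\lambda o_1)\le p_1-1$.
Let $a\in\Lambda$ be the element that sends $(o_1,o_2)$ to $(x,o_2)$.
Then $(a,1,0)\in\Div(\Delta)$ and $(a,1,0)^{-1}\alpha\in M$.
The case $p_2\ge1$ is similar.
By induction $\Div(\Delta)$ generates $M$.
It also generates $G$, since each element of $G$ is sent into $M$ by multiplication by a power of $\Delta$.

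The ordered set $(G,\le_L)$ is isomorphic to $\hat T_1\times\hat T_2$, where $\hat T_j$ is the set of pairs $(x,p)$ with $x$ a vertex of $T_j$ and $p\equiv d(o_j,x)\pmod2$, and where $(x,p)\le(x',p')$ if $d(x,x')\le p'-p$.
Let $(x,p)$ and $(x',p')$ be two incomparable elements of $\hat T_j$ and let $d=d(x,x')$.
Then $r=(d+p'-p)/2$ is an integer between $0$ and $d$.
Let $y$ be the vertex of $[x,x']$ at distance $r$ from $x$.
Then $(y,p+r)$ is an upper bound of both elements.
Let $(y',q)$ be another upper bound.
Since $y$ lies in $[y',x]$ or in $[y',x']$, we have $d(y,y')\le q-p-r$.
So, $(y,p+r)$ is the least upper bound.
Greatest lower bounds are obtained by changing the sign of $p$.
Hence $\hat T_1$, $\hat T_2$ and their product are lattices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm6_2}]
By Burger--Mozes \cite{BurMoz} (see also Rattaggi \cite{Rat}) we can choose $\Lambda$ so that it has a simple normal subgroup $\Lambda_0$ of finite index.
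The parity homomorphisms vanish on $\Lambda_0$, hence $\Lambda_0\times\{(0,0)\}$ is a normal subgroup of $G$, and the quotient is virtually $\Z^2$.
Being infinite and simple, $\Lambda_0$ lies in every finite index subgroup of $G$.
It is a cocompact lattice in ${\rm Aut}(T_1)\times{\rm Aut}(T_2)$, hence all its actions are trivial by Corollary \ref{corl3_2}.
\end{proof}

\begin{rem}
The group $G$ of Lemma \ref{lem6_3} lies in $\Lambda\times\Z^2$ and contains a finite index subgroup of $\Lambda$, so $G$ is virtually left-orderable if and only if $\Lambda$ is.
Thus Garside groups that are not virtually left-orderable can also be obtained from arithmetic lattices $\Lambda$ by means of \cite{Mor}.
The groups of Theorem \ref{thm6_2} are not residually finite, and they are out of reach of that method.
\end{rem}

\end{document}
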